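# Every uncountable regular cardinal can be extendible in HOD

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a huge cardinal we construct a model of ZFC in which every uncountable regular cardinal is extendible, and hence supercompact, in HOD. In this model the uncountable regular cardinals are indiscernibles for HOD, and $V_\theta^{\mathrm{HOD}}\prec \mathrm{HOD}$ for every uncountable cardinal $\theta$. The main tool is a homogeneous Prikry-type forcing that turns prescribed large cardinals into the successors of singular cardinals, simultaneously in all cofinalities.

## 1. Introduction

### Previous results

Cummings, Friedman and Golshani [5] started from GCH and a $\kappa^{+3}$-supercompact cardinal $\kappa$. They built a generic extension in which $\kappa$ is inaccessible and $(\alpha^+)^{\mathrm{HOD}}<\alpha^+$ for every infinite cardinal $\alpha<\kappa$. It has since been shown consistent that every uncountable regular cardinal $\theta$ is:

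* inaccessible in HOD (Golshani [11]);
* measurable in HOD (Gitik–Merimovich [8]);
* $\theta^+$-supercompact in HOD (Ben-Neria–Unger [2]);
* $\omega$-strongly measurable in HOD (Blue–Larson–Sargsyan [3], after Ben-Neria–Hayut [1] had treated successors of regular cardinals).

Cummings, Friedman, Magidor, Rinot and Sinapova [4] made the successor of a single singular cardinal of cofinality $\omega$ fully supercompact in HOD. Clubs of cardinals that are regular or large in HOD are constructed in [2], [9] and [12]. To my knowledge, $\theta^+$-supercompactness is the strongest large cardinal property that has been obtained in HOD for all uncountable regular $\theta$ at once.

### New results

Recall that $\kappa$ is *huge* if it is the critical point of an elementary embedding $j:V\to M$ with $M$ closed under $j(\kappa)$-sequences. Throughout, $V_\alpha$ without a superscript is computed in the ground model.

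**Theorem A.** *Let $j:V\to M$ witness that $\kappa$ is huge, and let $Y\subseteq\kappa$ satisfy $\kappa\in j(Y)$. There are an unbounded set $X\subseteq Y$ in $V$, consisting of inaccessible cardinals of $V$, and a set-generic extension $V^*$ such that, for $W=(V^*)_\kappa$:*

1. *$\kappa$ is inaccessible in $V^*$, so $W\models\mathrm{ZFC}$.*
2. *The uncountable regular cardinals of $W$ are exactly the members of $X$. The singular cardinals of $W$ are exactly the limit points of $X$ below $\kappa$.*
3. *$\mathrm{HOD}^{V^*}\subseteq V$ and $\mathrm{HOD}^W=\mathrm{HOD}^{V^*}\cap W=V_\kappa$.*

The conclusion of [5] follows immediately. A suitable choice of $Y$ gives much more.

**Theorem B.** *If $\kappa$ is huge, then $V^*$ can be chosen so that the following hold in $W$.*

1. *Every uncountable regular cardinal is extendible, hence supercompact, in HOD.*
2. *$V_\theta^{\mathrm{HOD}}\prec\mathrm{HOD}$ for every uncountable cardinal $\theta$.*
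3. *The uncountable regular cardinals are indiscernibles for HOD. More precisely, any two increasing $n$-tuples of uncountable regular cardinals $\geq\theta$ satisfy the same formulas in HOD, with parameters from $V_\theta^{\mathrm{HOD}}$.*
4. *Every ordinal definable closed unbounded class contains a singular cardinal that is extendible in HOD.*

**Corollary C.** *The following theories are equiconsistent, where $n$ ranges over the positive integers:*

* $\mathrm{ZFC}+\{$*there is an $n$-huge cardinal*$\}_n$;
* $\mathrm{ZFC}+\{$*every uncountable regular cardinal is $n$-huge in HOD*$\}_n$.

Clauses 2 and 3 of Theorem B describe HOD much as $0^\sharp$ describes $L$. Clauses 1 and 3 cannot be extended to all uncountable cardinals, since $\langle\aleph_n:n<\omega\rangle$ is definable and so $\aleph_\omega$ is always singular in HOD.

Our hypothesis is stronger than that of [5]. Some increase is unavoidable, because clause 1 gives an inner model with a proper class of extendible cardinals. We do not claim $\omega$-strong measurability, which is a property of the club filter of the outer model, and $W$ has no inaccessible cardinals. The construction in [3] obtains $\omega$-strong measurability from a much weaker hypothesis, but it assumes hod pair capturing. This excludes nontrivial supercompactness from the underlying HOD (see the introduction of [10]).

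### Method and credits

In [5] and [8] the cardinals of the final model are read off a Radin-generic club, so Prikry sequences end up in HOD. Here the cardinals are fixed in advance and the forcing is homogeneous.

Choosing a point at one coordinate of our forcing reflects all the lower coordinates. This idea comes from Gitik's overlapping extender forcing [7], which has a supercompact version due to Jirattikansakul [14]. The collapse by a union of small sets follows [4]. Lemmas 4.1 and 4.4 adapt Merimovich's genericity and properness arguments [17]. The isomorphisms in Section 5 overwrite Cohen parts, as in [8], and the final coding is McAloon's [16].

The additional ingredient is a commuting system of almost huge towers in which every reflected forcing has a prescribed length. We present the forcing topologically, which removes the usual bookkeeping of measure one sets.

### Conventions and standard facts

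A poset is *$\delta$-closed* if descending sequences of length $<\delta$ have lower bounds. It is *cone homogeneous* if any two conditions have extensions with isomorphic cones below them. Weakly homogeneous posets are cone homogeneous. Besides the theorems of Easton and Rowbottom, we use the following facts (see [6], [13]).

**(F1)** In a cone homogeneous poset, the trivial condition decides every statement with ground model parameters. A predicate for $V$ may be allowed in these statements.

**(F2)** (Easton's lemma.) Let $\delta$ be regular, let $\mathbb P$ be $\delta$-c.c., and let $\mathbb Q$ be $\delta$-closed. Every sequence of ordinals of length $<\delta$ in the extension by $\mathbb P\times\mathbb Q$ lies in the extension by $\mathbb P$.

**(F3)** Let $H$ be a set of ordinals in a set-generic extension of $V$. The least inner model $V[H]$ of ZFC containing $V$ and $H$ is a set-generic extension of $V$. It is the union of the models $L[a,H]$, for $a\in V$ a set of ordinals.

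## 2. Towers of measures

Fix $j,\kappa,Y$ as in Theorem A and let $\lambda=j(\kappa)$. Then $\lambda$ is inaccessible and $V_{\lambda+1}\subseteq M$.

For a set of ordinals $x$, let $e_x:\operatorname{ot}(x)\to x$ be its increasing enumeration. An *array* is a function $f:I\times\theta\to2$, where $I$ is a nonempty set of ordinals, called the *rows*, and $\theta=\operatorname{ht}(f)$ is an ordinal, called the *height*. For $x\subseteq\theta$, define an array $f\langle x\rangle$ on $I\times\operatorname{ot}(x)$ by
$$f\langle x\rangle(\sigma,\xi)=f(\sigma,e_x(\xi)).$$

**Definition 2.1.** Let $\rho<\delta$ be inaccessible. A *$(\rho,\delta)$-tower* is a sequence $\langle U^\theta:\theta<\delta\rangle$ such that:

* $U^\theta$ is a fine $\rho$-complete ultrafilter on $P_\rho\theta$ (principal when $\theta<\rho$);
* for $\theta\le\theta'$, the map $x\mapsto x\cap\theta$ projects $U^{\theta'}$ to $U^\theta$.

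We write $\forall^*x\in P_\rho\theta$ for "for $U^\theta$-almost all $x$".

The tower *integrates below $\nu$*, where $\rho<\nu\le\delta$, if the following holds. Let $I$ be a nonempty bounded subset of $\rho$, and let $f$ be an array on $I\times\theta$ with $\theta<\nu$. For each $x\in P_\rho\theta$, let $g_x\supseteq f\langle x\rangle$ be an array with rows $I$ and height $<\rho$. Then there is an array $f'\supseteq f$ with rows $I$ and height $\theta'<\nu$ such that
$$\forall^*x\in P_\rho\theta'\quad f'\langle x\rangle=g_{x\cap\theta}.$$

For $\sigma<\rho$, a $(\sigma,\delta)$-tower and a $(\rho,\delta)$-tower *commute* if, for every $\theta<\delta$ and every relation $R$,
$$\forall^*x\in P_\sigma\theta\ \ \forall^*y\in P_\rho\theta\ \ R(y,e_y^{-1}[x])
\iff
\forall^*y\in P_\rho\theta\ \ \forall^*z\in P_\sigma(\operatorname{ot}y)\ \ R(y,z).$$

Integration is a form of the usual tower criterion for almost hugeness [15, §24].

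**Lemma 2.2.** *There is an unbounded set $X\subseteq Y$ of inaccessible cardinals, containing none of its limit points, and there are $(\rho,\lambda)$-towers $\vec U_\rho$ for $\rho\in X$, such that:*

* *any two of these towers commute;*
* *$\vec U_\rho$ integrates below every $\nu\in X\cup\{\lambda\}$ with $\nu>\rho$.*

*Proof.* For $\delta=\lambda$, the notions in Definition 2.1 involve only quantification over $V_\lambda$. They are therefore absolute between $V$ and $M$. Define a $(\kappa,\lambda)$-tower $\vec U_\kappa\in M$ by
$$A\in U_\kappa^\theta\iff j[\theta]\in j(A).$$

*This tower integrates below $\lambda$.* Every array $f$ with rows bounded in $\kappa$ and height $\theta<\lambda$ satisfies $j(f)\langle j[\theta]\rangle=f$. Given $f$ and $g=\langle g_x\rangle_x$ as in the definition, let $f'=j(g)_{j[\theta]}$. Then $f'$ extends $f$ and has some height $\theta'<\lambda$. Moreover
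$$j(f')\langle j[\theta']\rangle=f'=j(g)_{j[\theta']\cap j(\theta)},$$
as required.

*If $\vec u$ is a $(\sigma,\kappa)$-tower, then $j(\vec u)$ commutes with $\vec U_\kappa$.* We have $j(\vec u)\restriction\kappa=\vec u$. Also $e_{j[\theta]}^{-1}[j(x)]=x$ for $x\in P_\sigma\theta$. Hence both sides of the required equivalence say that
$$\{x\in P_\sigma\theta:(j[\theta],x)\in j(R)\}\in j(\vec u)^\theta .$$

Now choose, by recursion on $\alpha<\kappa$, an inaccessible $\rho_\alpha\in Y$ with $\rho_\alpha>\sup_{\beta<\alpha}\rho_\beta$, and a $(\rho_\alpha,\kappa)$-tower $\vec u_\alpha$, such that:

* $\vec u_\alpha$ integrates below $\kappa$;
* for every $\beta<\alpha$, the tower $\vec u_\beta$ commutes with $\vec u_\alpha$ and integrates below $\rho_\alpha$.

To see that a choice exists at stage $\alpha$, apply $j$ to this assertion. The earlier choices become $\langle(\rho_\beta,j(\vec u_\beta)):\beta<\alpha\rangle$. Each $j(\vec u_\beta)$ integrates below $\kappa$, because its restriction to $\kappa$ is $\vec u_\beta$. By the two preceding paragraphs, $(\kappa,\vec U_\kappa)$ is a witness in $M$. So a choice exists by elementarity.

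Finally put $X=\{\rho_\alpha:\alpha<\kappa\}$ and $\vec U_{\rho_\alpha}=j(\vec u_\alpha)$. ∎

Fix these objects, and let $K=\{\omega\}\cup X\cup\{\lambda\}$. From now on $\mu,\nu,\rho,\sigma,\tau$ denote members of $K$.

For $\nu>\omega$ put $\nu^-=\sup(K\cap\nu)$, so that $\nu^-<\nu$. For $\mu<\lambda$, let $\hat\mu\in X$ be the next member of $K$ above $\mu$.

## 3. The forcing

### Blocks

For $\mu<\nu$, let $Q(\mu,\nu)$ be the set of arrays with rows $K\cap[\mu,\nu)$ and height $<\nu$. We call these arrays *blocks*, and regard each as labelled with its pair $(\mu,\nu)$. The set $Q(\mu,\nu)$ has size $\nu$ and is closed under increasing unions of length $<\nu$.

Let $f\in Q(\mu,\nu)$ have height $\theta$, let $\mu<\rho<\nu$, and let $x\in P_\rho\theta$. *Splitting $f$ at $\rho$ by $x$* produces two blocks.

* The lower block $f_{\rho,x}\in Q(\mu,\rho)$ is the restriction of $f\langle x\rangle$ to the rows below $\rho$.
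* The upper block $f^{\rho,x}\in Q(\rho,\nu)$ is the restriction of $f$ to the rows $\geq\rho$, with the entries at $(\rho,\xi)$ flipped for $\xi\in x$.

The following identities are immediate. If $f\subseteq g\in Q(\mu,\nu)$ and $y\in P_\rho(\operatorname{ht}g)$, then
$$f_{\rho,y\cap\theta}\subseteq g_{\rho,y},\qquad f^{\rho,y\cap\theta}\subseteq g^{\rho,y}.\tag{1}$$
If $\mu<\sigma<\rho<\nu$, $x\in P_\sigma\theta$ and $y\in P_\rho\theta$, then
$$(f^{\sigma,x})^{\rho,y}=f^{\rho,y}.\tag{2}$$
If in addition $x\subseteq y$ and $z=e_y^{-1}[x]$, then
$$f_{\sigma,x}=(f_{\rho,y})_{\sigma,z},\qquad (f^{\sigma,x})_{\rho,y}=(f_{\rho,y})^{\sigma,z}.\tag{3}$$

Applying integration to the rows below $\rho$, and padding the other rows with zeros, gives:

**(Int)** If $f_{\rho,x}\subseteq g_x\in Q(\mu,\rho)$ for each $x\in P_\rho\theta$, then there is $f'\supseteq f$ in $Q(\mu,\nu)$ with $f'_{\rho,y}=g_{y\cap\theta}$ for almost all $y\in P_\rho(\operatorname{ht}f')$.

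### Stems and open sets

A *stem* from $\mu$ to $\nu$ is a sequence $s=(f_0,\dots,f_n)$, where
$$\mu=\mu_0<\dots<\mu_{n+1}=\nu\quad\text{and}\quad f_i\in Q(\mu_i,\mu_{i+1}).$$
Its *cuts* are $\mu_1,\dots,\mu_n$. The other members of $K\cap(\mu,\nu)$ are *free* in $s$.

Let $S(\mu,\nu)$ be the set of these stems, and let $S(\mu,\mu)$ consist of the empty sequence. Then $|S(\mu,\nu)|\le\nu$.

Write $t\sqsupseteq s$ if $t$ has the same cuts as $s$ and each block of $t$ extends the corresponding block of $s$.

Suppose $\mu_i<\rho<\mu_{i+1}$ and $x\in P_\rho(\operatorname{ht}f_i)$. Let $s[\rho,x]$ be the stem obtained by replacing $f_i$ with the two blocks $(f_i)_{\rho,x}$ and $(f_i)^{\rho,x}$. In this context, "almost all $x$" refers to $U_\rho^{\operatorname{ht}f_i}$.

Call $T\subseteq S(\mu,\nu)$ *open* if for every $s\in T$:

* every $t\sqsupseteq s$ belongs to $T$;
* for every $\rho$ free in $s$, we have $s[\rho,x]\in T$ for almost all $x$.

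This defines a topology. By the completeness of the measures, *any intersection of fewer than $\hat\mu$ open subsets of $S(\mu,\nu)$ is open.*

**Definition.** $\mathbb P(\mu,\nu)$ is the set of nonempty open subsets of $S(\mu,\nu)$, ordered by inclusion.

Its Boolean completion is the regular open algebra of $S(\mu,\nu)$, so Boolean values $\|\varphi\|$ are regular open sets. We write $-B$ for the interior of the complement of $B$.

For $\mu\le\sigma<\nu$, a set $B\subseteq S(\mu,\nu)$ and a block $f\in Q(\sigma,\nu)$, put
$$B/f=\{l\in S(\mu,\sigma):l^\frown f\in B\}.$$

**Lemma 3.1.** *Let $\mu\le\sigma<\nu$.*

*(a) Concatenation is a homeomorphism of $S(\mu,\sigma)\times S(\sigma,\nu)$ onto a dense open subset of $S(\mu,\nu)$. Hence $\mathbb P(\mu,\sigma)\times\mathbb P(\sigma,\nu)$ embeds densely into $\mathbb P(\mu,\nu)$.*

*(b) If $B\subseteq S(\mu,\nu)$ is regular open and $f\in Q(\sigma,\nu)$, then $B/f$ is regular open.*

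*Proof.* The case $\sigma=\mu$ is trivial, so assume $\sigma>\mu$.

(a) The range is the set of stems with a cut at $\sigma$. This set is open. It is dense because a stem in an open set can be split at any free point without leaving that set. Identify it with the product.

By the definition of the topology, a subset $T$ of it is open in $S(\mu,\nu)$ if and only if all its horizontal and vertical sections are open. In particular, sets open in the product topology are open.

Conversely, let $T$ be open and $l^\frown t\in T$. Put
$$T_0=\{l':l'^\frown t\in T\},\qquad T_1=\bigcap_{l'\in T_0}\{t':l'^\frown t'\in T\}.$$
Both sets are open, since $|T_0|\le\sigma<\hat\sigma$. Also $(l,t)\in T_0\times T_1\subseteq T$.

(b) The set $B/f$ is open. As in (a), there is an open $T_1$ containing the one-block stem $(f)$ with $(B/f)\times T_1\subseteq B$. Let $O$ be the interior of the closure of $B/f$. Then $O\times T_1$ is an open subset of the closure of $B$, so it is contained in $B$. Thus $O\subseteq B/f$. ∎

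**Lemma 3.2.** *Let $B\subseteq S(\mu,\nu)$ be regular open, and let $\rho$ be free in $s$. Then $s\in B$ if and only if $s[\rho,y]\in B$ for almost all $y$.*

*Proof.* We first check that, for distinct $\sigma,\rho$ free in a stem $t$,
$$\forall^*x\,\forall^*y\ \ t[\sigma,x][\rho,y]\in B\iff\forall^*y\,\forall^*z\ \ t[\rho,y][\sigma,z]\in B.\tag{4}$$
By symmetry assume $\sigma<\rho$.

If no cut separates $\sigma$ and $\rho$, then for each $x$ almost all $y$ contain $x$. So (4) follows from (2), (3) and the commutation of the towers.

If a cut separates them, the two splittings act on different blocks. The measure at $\sigma$ then lives on a set of size $<\rho$. So (4) follows from the $\rho$-completeness of the ultrafilter at $\rho$.

Now let
$$B'=B\cup\{t:\rho\text{ is free in }t\text{ and }\forall^*y\ t[\rho,y]\in B\}.$$
We claim that $B'$ is open. Let $t$ belong to the second set.

* Every $t'\sqsupseteq t$ belongs to that set, by (1) and the projection property of the tower.
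* Almost all splittings of $t$ at $\rho$ lie in $B$.
* If $\sigma\neq\rho$ is free in $t$, then the right side of (4) holds because $B$ is open. Hence $t[\sigma,x]\in B'$ for almost all $x$.

Every neighbourhood of a point of $B'$ meets $B$. Since $B$ is regular open, $B'=B$. This proves the implication from right to left. The converse holds because $B$ is open. ∎

## 4. The Prikry property and preservation of regularity

Call $D\subseteq Q(\sigma,\nu)$ *thick* if it is closed under extension and every block in $Q(\sigma,\nu)$ has an extension in $D$. An intersection of fewer than $\nu$ thick sets is thick.

**Lemma 4.1.** *Suppose $D_\sigma\subseteq Q(\sigma,\nu)$ is thick for each $\sigma\in K\cap[\mu,\nu)$. There are thick sets $E_\sigma\subseteq D_\sigma$ such that $f^{\rho,x}\in E_\rho$ whenever $f\in E_\sigma$, $\sigma<\rho<\nu$ and $x\in P_\rho(\operatorname{ht}f)$.*

*Proof.* Let $E_\sigma$ consist of those $f\in D_\sigma$ with $f^{\rho,x}\in D_\rho$ for all such $\rho$ and $x$. It is closed under extension by (1). The required implication follows from (2). It remains to extend an arbitrary block into $E_\sigma$.

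Given $g\in Q(\sigma,\nu)$ and one pair $(\rho,x)$, extend $g^{\rho,x}$ to a member of $D_\rho$. Append the new columns to $g$, with zeros in the rows below $\rho$. Every extension $g'$ of the resulting block satisfies $(g')^{\rho,x}\in D_\rho$.

For a given height there are fewer than $\nu$ pairs $(\rho,x)$. So, starting from any $f_0\in D_\sigma$, we can build an increasing sequence $\langle f_i:i<(\nu^-)^+\rangle$ such that
$$(f_{i+1})^{\rho,x}\in D_\rho\quad\text{for all }\rho\in K\cap(\sigma,\nu)\text{ and }x\in P_\rho(\operatorname{ht}f_i).$$
Let $f$ be its union. Each $x\in P_\rho(\operatorname{ht}f)$ has size $<\nu^-$, so it is contained in some $\operatorname{ht}f_i$. Therefore $f\in E_\sigma$. ∎

Let $B\subseteq S(\mu,\nu)$ be regular open. Say that $f\in Q(\sigma,\nu)$ *decides* $B$ if
$$(-B)/f=-(B/f).$$
By Lemma 3.1(b), this is equivalent to $B/f\cup(-B)/f$ being dense in $S(\mu,\sigma)$. In particular, every extension of a deciding block decides $B$.

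**Lemma 4.2.** *For $\mu\le\sigma<\nu$ and regular open $B\subseteq S(\mu,\nu)$, the set of $f\in Q(\sigma,\nu)$ that decide $B$ is thick.*

*Proof.* We argue by induction on $\nu$, treating all $\sigma$ together. Put $B_0=B$ and $B_1=-B$.

*Stable blocks.* Call $f\in Q(\sigma,\nu)$ *stable* if $B_i/f'=B_i/f$ for all $f'\supseteq f$ and $i<2$. For each $l\in S(\mu,\sigma)$ and $i<2$, the set
$$\{f: l^\frown f\in B_i,\text{ or no }f'\supseteq f\text{ has }l^\frown f'\in B_i\}$$
is thick. There are fewer than $\nu$ such pairs $(l,i)$, so the stable blocks form a thick set. Apply Lemma 4.1 to the sets of stable blocks to obtain sets $E_\sigma$.

*Good blocks.* Let $\sigma<\rho<\nu$. Call $f\in E_\sigma$ *$\rho$-good* if, for almost all $x$, the block $f_{\rho,x}$ decides both $B_0/f^{\rho,x}$ and $B_1/f^{\rho,x}$. These are regular open subsets of $S(\mu,\rho)$.

We claim that the $\rho$-good blocks form a thick set. If $f\in E_\sigma$ has height $\theta$ and $f'\supseteq f$, then (1) and the stability of $f^{\rho,y\cap\theta}$ give
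$$B_i/(f')^{\rho,y}=B_i/f^{\rho,y\cap\theta}\quad\text{for all }y\in P_\rho(\operatorname{ht}f').\tag{5}$$
Together with (1), this shows that extensions of $\rho$-good blocks are $\rho$-good.

Now let $f\in E_\sigma$ be arbitrary. By the induction hypothesis at $\rho$, choose for each $x$ a block $g_x\supseteq f_{\rho,x}$ in $Q(\sigma,\rho)$ that decides both sets $B_i/f^{\rho,x}$. The extension $f'$ supplied by (Int) is $\rho$-good by (5). This proves the claim.

Since $|K\cap\nu|<\nu$, the blocks in $E_\sigma$ that are $\rho$-good for every $\rho\in K\cap(\sigma,\nu)$ form a thick set. Apply Lemma 4.1 to these sets to obtain sets $E'_\sigma$.

*Every block in $E'_\sigma$ decides $B$.* Put
$$Z_f=-(B_0/f)\cap-(B_1/f),$$
$$Z=\{l^\frown f:\ \sigma\in K\cap[\mu,\nu),\ f\in E'_\sigma,\ l\in Z_f\}.$$
We show that $Z$ is open. Let $l^\frown f\in Z$ with $f\in E'_\sigma$.

All $\sqsupseteq$-extensions of $l^\frown f$ lie in $Z$, because $f$ is stable and $Z_f$ is open. Almost all splittings at a free $\rho<\sigma$ lie in $Z$, because $Z_f$ is open.

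Suppose $\sigma<\rho<\nu$. Apply Lemma 3.2 to each stem $l'^\frown f$ with $l'\in S(\mu,\sigma)$. There are fewer than $\rho$ of them, so for almost all $x$,
$$(B_i/f^{\rho,x})/f_{\rho,x}=B_i/f\qquad(i<2).$$
Since $f$ is $\rho$-good, it follows that for almost all $x$,
$$\bigl(-(B_i/f^{\rho,x})\bigr)/f_{\rho,x}=-(B_i/f)\qquad(i<2).$$
The right side contains $l$ for both $i$, so $l^\frown f_{\rho,x}\in Z_{f^{\rho,x}}$. Also $f^{\rho,x}\in E'_\rho$. Hence $(l^\frown f)[\rho,x]\in Z$ for almost all $x$.

Thus $Z$ is open. It is disjoint from the dense set $B_0\cup B_1$, so it is empty. Therefore $Z_f=\emptyset$ for every $f\in E'_\sigma$, which says that $f$ decides $B$. ∎

**Corollary 4.3.** *For every regular open $B\subseteq S(\mu,\nu)$, every stem $s$ has an extension $t\sqsupseteq s$ in $B\cup-B$. Consequently $\mathbb P(\mu,\nu)$ adds no bounded subsets of $\hat\mu$.*

*Proof.* For the first assertion, use induction on the number of blocks. Write $s=l^\frown f$ and extend $f$ to a block $f'$ deciding $B$. Then extend $l$ into $B/f'\cup-(B/f')$. This last step is automatic if $l$ is empty.

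For the second assertion, let $T$ be a condition and let $\dot a$ name a subset of some $\eta<\hat\mu$. Start from a stem in $T$ and apply the first assertion $\eta$ times, taking blockwise unions at limits. We obtain $t\in T$ such that, for each $\xi<\eta$, $t$ belongs to one of $\|\xi\in\dot a\|$ and $\|\xi\notin\dot a\|$. Call that set $B_\xi$. Then $T\cap\bigcap_{\xi<\eta}B_\xi$ is a nonempty open set that decides $\dot a$. ∎

**Lemma 4.4.** *For $\mu<\nu$, the forcing $\mathbb P(\mu,\nu)$ preserves the regularity of $\nu$.*

*Proof.* Let $\dot u$ name a function from some $\eta<\nu$ to $\nu$, and let $T$ be a condition. Put $O_{\xi,\beta}=\|\dot u(\xi)=\beta\|$ and $O_\xi=\bigcup_\beta O_{\xi,\beta}$. For fixed $\xi$, the sets $O_{\xi,\beta}$ are pairwise disjoint.

Let $D_\sigma$ be the set of $f\in Q(\sigma,\nu)$ such that $O_\xi/f'=O_\xi/f$ for all $\xi<\eta$ and $f'\supseteq f$. It is thick, by the argument given for stable blocks. Take sets $E_\sigma$ from Lemma 4.1, and choose $l^\frown f\in T$ with $f\in E_\sigma$ for some $\sigma$. Put
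$$F=\{f\}\cup\{f^{\rho,x}:\sigma<\rho<\nu,\ x\in P_\rho(\operatorname{ht}f)\}.$$
Let $T'$ be the set of stems in $T$ whose last block extends a member of $F$. It is nonempty, and it is open by (1) and (2).

There are fewer than $\nu$ stems whose last block belongs to $F$. So the set $\Gamma$ of those $\beta$ for which some $O_{\xi,\beta}$ contains such a stem has size $<\nu$.

Suppose that $l'^\frown g\in T'\cap O_{\xi,\beta}$, with $g\supseteq h\in F$. Since $h$ belongs to one of the sets $D_\rho$, we have $l'^\frown h\in O_{\xi,\beta'}$ for some $\beta'$. Then $l'^\frown g\in O_{\xi,\beta'}$, so $\beta=\beta'\in\Gamma$. Hence $T'$ forces $\operatorname{ran}\dot u\subseteq\Gamma$. ∎

## 5. Homogeneity and collapsing

Fix $\mu<\nu$ and an ordinal $\theta<\nu$. A *chain* is a finite function
$$c=\{(\mu_1,x_1),\dots,(\mu_n,x_n)\},$$
possibly empty, such that $\mu<\mu_1<\dots<\mu_n<\nu$ and
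$$x_i\in P_{\mu_i}\theta,\qquad x_1\subseteq\dots\subseteq x_n,\qquad K\cap\theta\cap(\mu_i+1)\subseteq x_i.$$
Put $\mu_0=\mu$, $\mu_{n+1}=\nu$, $x_0=\emptyset$ and $x_{n+1}=\theta$.

For $f\in Q(\mu,\nu)$ of height $\theta$, let $f[c]$ be the following stem with cuts $\mu_1,\dots,\mu_n$. Its $i$-th block, for $0\le i\le n$, has height $\operatorname{ot}(x_{i+1})$. The entry of that block at $(\sigma,\xi)$ is $f(\sigma,e_{x_{i+1}}(\xi))$, flipped exactly when $\sigma=\mu_i$ and $e_{x_{i+1}}(\xi)\in x_i$. Put
$$C(f)=\{t\in S(\mu,\nu):t\sqsupseteq f[c]\text{ for some chain }c\}.$$

*The chain $c$ is determined by $t$ and $f$.* Its domain is the set of cuts of $t$. Once $x_{i+1}$ is known, its subset $x_i$ can be read off row $\mu_i$ of the $i$-th block of $t$, so we recover the sets from the top down. Write $c_t$ for this chain.

Next we examine splitting. Suppose $t\sqsupseteq f[c]$ and $\mu_i<\rho<\mu_{i+1}$. When $t[\rho,y]$ is defined, put
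$$\bar y=y\cap\operatorname{ot}(x_{i+1}),\qquad c^y=c\cup\{(\rho,\,e_{x_{i+1}}[\bar y])\}.$$
The set $x_i\cup(K\cap\theta\cap(\rho+1))$ is a subset of $x_{i+1}$ of size $<\rho$. By fineness and completeness, $c^y$ is therefore a chain for almost all $y$.

The increasing enumeration of $e_{x_{i+1}}[\bar y]$ is $e_{x_{i+1}}\circ e_{\bar y}$. So whenever $c^y$ is a chain, the definitions and (1) give
$$t[\rho,y]\sqsupseteq f[c][\rho,\bar y]=f[c^y].\tag{6}$$
It follows that $C(f)$ is open, as is each set
$$C(f,\rho,x)=\{t\in C(f):(\rho,x)\in c_t\}.$$

**Lemma 5.1.** *$\mathbb P(\mu,\nu)$ is cone homogeneous.*

*Proof.* First let $f,g\in Q(\mu,\nu)$ have the same height. For $t\in C(f)$, let $h(t)$ be obtained by overwriting the part $f[c_t]$ of $t$ with $g[c_t]$.

By uniqueness of chains, $h$ is a bijection from $C(f)$ onto $C(g)$, and its inverse is defined symmetrically. It preserves $\sqsupseteq$ and sends the one-block stem $(f)$ to $(g)$.

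If $(c_t)^y$ is a chain, then
$$h(t[\rho,y])=h(t)[\rho,y].$$
Indeed, by (6) both sides extend $g[(c_t)^y]$. Their remaining entries are computed in the same way from $y$ and the entries of $t$ outside $f[c_t]$.

Thus $h$ commutes with almost all splittings, so preimages of open sets are open. By symmetry, $h$ is a homeomorphism.

Now let $T,T'$ be conditions. By splitting finitely often and then extending, find $s\in T$ and $s'\in T'$ that have the same cuts and whose corresponding blocks have equal heights. Take the product of the above homeomorphisms, one for each block. By Lemma 3.1(a), this is a homeomorphism $k$ between open neighbourhoods of $s$ and $s'$, and $k(s)=s'$. The conditions $T\cap k^{-1}[T']\subseteq T$ and $k[T\cap k^{-1}[T']]\subseteq T'$ have isomorphic cones. ∎

**Lemma 5.2.** *Suppose $\mu<\nu$ and $K\cap\nu$ has no largest element. Put $\gamma=\nu^-$. Then $\mathbb P(\mu,\nu)$ forces that every ordinal below $\nu$ has cardinality at most $\gamma$. If $\gamma$ is regular in $V$, it also forces $\operatorname{cf}\gamma=\omega$.*

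*Proof.* Every condition contains stems whose last block has arbitrarily large height below $\nu$. By Lemma 3.1(a) and density, it therefore suffices to prove the following. If $f\in Q(\sigma,\nu)$ has height $\theta\geq\gamma$, then $C(f)$ forces in $\mathbb P(\sigma,\nu)$ that $|\theta|\le\gamma$, and that $\operatorname{cf}\gamma=\omega$ if $\gamma$ is regular in $V$.

Let $G$ be generic with $C(f)\in G$. For $\sigma<\rho<\nu$, the open sets $C(f,\rho,x)$ are pairwise disjoint, and their union is dense in $C(f)$. So there is a unique $x_\rho\in(P_\rho\theta)^V$ with $C(f,\rho,x_\rho)\in G$.

By the definition of a chain, the sets $x_\rho$ increase with $\rho$, and $\rho\in x_\rho$. Put $x_\nu=\theta$. We claim that
$$x_\tau=\bigcup_{\sigma<\rho<\tau}x_\rho\quad\text{whenever }\sigma<\tau\le\nu\text{ and }K\cap\tau\text{ has no largest element.}\tag{7}$$

Let $\xi\in x_\tau$. Let $T$ be any condition below $C(f,\tau,x_\tau)$, or below $C(f)$ if $\tau=\nu$. Pick $t\in T$, and pick $\rho\in K\cap(\sigma,\tau)$ above all cuts of $t$ below $\tau$. By (6) and fineness, for almost all $y$ the stem $t[\rho,y]$ lies in $T\cap C(f,\rho,x)$ for some $x$ containing $\xi$. So (7) follows by density.

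Taking $\tau=\nu$ in (7) gives $|\theta|\le\gamma$.

Suppose now that $\gamma$ is regular in $V$. Then $x_\rho\cap\gamma$ is bounded in $\gamma$ for each $\rho<\nu$. Choose an increasing sequence $\langle\rho_n:n<\omega\rangle$ in $K\cap(\sigma,\nu)$ with $x_{\rho_n}\cap\gamma\subseteq\rho_{n+1}$.

If this sequence were bounded in $\gamma$, let $\tau<\gamma$ be the least member of $K$ above it. By (7),
$$\tau\in x_\tau\cap\gamma=\bigcup_n(x_{\rho_n}\cap\gamma)\subseteq\sup_n\rho_n,$$
a contradiction. So $\operatorname{cf}\gamma=\omega$. ∎

## 6. Proof of Theorem A

### Step 1. The extension by $\mathbb P(\omega,\lambda)$

Let $G$ be generic for $\mathbb P(\omega,\lambda)$. For $\mu\in K\cap\kappa$, Lemma 3.1 gives $V[G]=V[G_\mu\times G^\mu]$, where $G_\mu$ is generic for $\mathbb P(\omega,\mu)$ and $G^\mu$ is generic for $\mathbb P(\mu,\lambda)$. The first factor has size at most $2^\mu<\hat\mu$, and it is trivial when $\mu=\omega$.

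**(a)** *Every bounded subset of $\hat\mu$ in $V[G]$ belongs to $V[G_\mu]$.*

Such a set has a $\mathbb P(\omega,\mu)$-name in $V[G^\mu]$ that is coded by a bounded subset of $\hat\mu$. This name lies in $V$ by Corollary 4.3.

**(b)** *In $V[G]$, every member of $X$ is regular and every $\hat\mu$ is inaccessible. If $\gamma<\kappa$ is a limit point of $X$, then $\gamma$ is a singular strong limit cardinal and $\gamma^+=\min(X\setminus\gamma)$.*

Each $\mu\in X$ is regular in $V[G_\mu]$ by Lemma 4.4, and hence in $V[G]$ by (a). Clause (a) also shows that $\hat\mu$ remains a strong limit. The rest follows from Lemma 5.2, applied with $\nu=\min(X\setminus\gamma)$.

**(c)** *Suppose $b$ is a subset of a member of $V[G_\mu]$, and $b$ is definable in $(V[G],\in,V)$ from parameters in $V[G_\mu]$. Then $b\in V[G_\mu]$.*

The isomorphisms of Lemma 5.1 still witness the cone homogeneity of $\mathbb P(\mu,\lambda)^V$ in $V[G_\mu]$, so (F1) applies.

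By Lemma 5.2, $\kappa$ is singular in $V[G]$. We next pass to a model with the same bounded subsets of $\kappa$ in which $\kappa$ is regular. This is a version of the familiar procedure of forcing choice over a symmetric extension.

### Step 2. Restoring the inaccessibility of $\kappa$

Let $\mathbb H=(2^{<\kappa})^{V[G]}$, ordered by end-extension. Let $H:\kappa\to2$ be $\mathbb H$-generic over $V[G]$, and put $N_1=V[H]$. By (F3), $N_1$ is a set-generic extension of $V$.

By density, every member of $\mathbb H$ occurs as a segment of $H$. So $N_1$ contains every bounded subset of $\kappa$ in $V[G]$.

**Claim 1.** *If $0<\eta<\kappa$ and $u:\eta\to\kappa$ belongs to $N_1$, then $u\in V[G_\mu]$ for some $\mu\in X$.*

*Proof.* By (F3), $u$ is the $\zeta$-th element of $L[a,H]$ for some ordinal $\zeta$ and some set of ordinals $a\in V$. Let $\dot u$ be an $\mathbb H$-name for the $\zeta$-th element of $L[a,\dot H]$ if that is a function from $\eta$ to $\kappa$, and for the zero function otherwise.

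The relation "$p\Vdash\dot u(\xi)=\beta$" is definable in $V[G]$ from parameters in $V$. Let $\Delta_\xi$ be the dense set of conditions deciding $\dot u(\xi)$.

Fix $\alpha<\kappa$ and $\mu\in X$ above $\alpha$. Consider the function on $(2^{\le\alpha})^{V[G]}\times\eta$ that sends $(p,\xi)$ to the least length of an extension of $p$ in $\Delta_\xi$. By (a) and (c), it belongs to $V[G_\mu]$, where $\kappa$ is inaccessible. So the supremum $\Phi(\alpha)$ of its range satisfies $\alpha\le\Phi(\alpha)<\kappa$.

The function $\Phi:\kappa\to\kappa$ is definable in $V[G]$ from parameters in $V$. So $\Phi\in V$ by (c).

Given $p\in\mathbb H$, let $\alpha_0$ be its length, let $\alpha_{\xi+1}=\Phi(\alpha_\xi)$, and take suprema at limits. The sequence $\langle\alpha_\xi:\xi\le\eta\rangle$ is computed in $V$, where $\kappa$ is regular, so all its terms are below $\kappa$.

In $V[G]$, choose a continuous $\subseteq$-increasing sequence $\langle p_\xi:\xi\le\eta\rangle$ such that $p_0=p$, each $p_\xi$ has length at most $\alpha_\xi$, and $p_{\xi+1}\in\Delta_\xi$. Then $p_\eta\in\mathbb H$ decides every value of $\dot u$.

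By density, some initial segment $q$ of $H$ decides every value of $\dot u$. Thus $u$ is definable in $V[G]$ from $q$ and parameters in $V$. By (a), $q$ lies in some $V[G_\mu]$, and then so does $u$, by (c). ∎

By Claim 1, $\kappa$ is regular in $N_1$, and $N_1$ and $V[G]$ have the same bounded subsets of $\kappa$. Hence (b) holds in $N_1$, and $\kappa$ is inaccessible there.

Call a generic extension $N$ of $V$ *conservative* if every set of ordinals definable in $N$ from parameters in $V$ belongs to $V$.

**Claim 2.** *$N_1$ is conservative.*

*Proof.* Let $p,q\in\mathbb H$ have equal length. Replacing the initial segment $p$ by $q$ is an isomorphism between the cones below $p$ and $q$. It turns a generic $H'\supseteq p$ into a generic $H''\supseteq q$. Since $V[H']$ and $V[H'']$ both contain $p$ and $q$, they are equal.

So for $a\in V$ and an ordinal $\xi$, every statement "$V[\dot H]\models\varphi(\xi,a)$" is decided by the trivial condition of $\mathbb H$. A set of ordinals definable in $N_1$ from $a$ is therefore definable in $(V[G],\in,V)$ from $a$ and $\kappa$. It belongs to $V$ by (c) with $\mu=\omega$. ∎

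By (F1), a conservative model remains conservative after forcing with a weakly homogeneous poset that is definable in it from parameters in $V$. Both remaining steps are of this kind.

### Step 3. Collapsing the remaining intervals

In $N_1$, let
$$\mathbb C=\prod_{\mu\in K\cap\kappa}\operatorname{Col}(\mu,{<}\hat\mu),$$
with full support. It is weakly homogeneous and definable from $X$. Let $N_2$ be a $\mathbb C$-generic extension of $N_1$.

For each $\mu\in K\cap\kappa$, write $\mathbb C=\mathbb C_{\le\mu}\times\mathbb C_{>\mu}$. Since $\hat\mu$ is inaccessible in $N_1$, the first factor is $\hat\mu$-c.c. and has size $\hat\mu$. The second factor is $\hat\mu$-closed. By (F2):

**(d)** *Every sequence of ordinals of length $<\hat\mu$ in $N_2$ lies in the extension of $N_1$ by $\mathbb C_{\le\mu}$.*

It follows that $\kappa$ remains inaccessible, that each $\hat\mu$ remains regular, and that $2^{|\mu|}=|\mu|^+=\hat\mu$ in $N_2$.

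Let $\gamma<\kappa$ be a limit point of $X$, and let $\nu=\min(X\setminus\gamma)=(\gamma^+)^{N_1}$. Then $\gamma$ is a singular strong limit cardinal in $N_2$.

If $\nu$ were not regular in $N_2$, its cofinality would be below $\gamma$. By (d), a forcing of size $<\gamma$ would then singularize $\nu$ over $N_1$, which is impossible. So $\nu=\gamma^+$ in $N_2$.

Moreover $2^\gamma=\gamma^{\operatorname{cf}\gamma}$ in $N_2$. By (d), all functions from $\operatorname{cf}\gamma$ to $\gamma$ lie in one extension of $N_1$ by a forcing of size $<\gamma$. So there are at most $(2^\gamma)^{N_1}<\hat\nu$ of them. Since $\hat\nu=\nu^+$ in $N_2$, we get $2^\gamma=\nu$.

Thus, below $\kappa$, the model $N_2$ satisfies GCH, its uncountable regular cardinals are the members of $X$, and its singular cardinals are the limit points of $X$.

### Step 4. Coding $V_\kappa$

In $V$, choose $A\subseteq\kappa$ such that every bounded subset of $\kappa$ has the form $\{\xi<\eta:\alpha+\xi\in A\}$ for some $\alpha,\eta<\kappa$.

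Over $N_2$, force with the Easton product that makes, for $\alpha<\kappa$,
$$2^{\aleph_{\alpha+1}}=\begin{cases}\aleph_{\alpha+3}&\text{if }\alpha\in A,\\ \aleph_{\alpha+2}&\text{if }\alpha\notin A.\end{cases}$$
Since GCH holds below the inaccessible $\kappa$, this forcing preserves cofinalities up to $\kappa$ and keeps $\kappa$ inaccessible. Let $V^*$ be the extension and $W=(V^*)_\kappa$. Clauses 1 and 2 of Theorem A hold.

The Easton product is weakly homogeneous and definable from $A$ and $\kappa$. So $V^*$ is conservative. Every member of HOD is coded by an ordinal definable set of ordinals, so $\mathrm{HOD}^{V^*}\subseteq V$.

On the other hand, $A$ is definable over $W$. Hence every bounded subset of $\kappa$ in $V$ belongs to $\mathrm{HOD}^W$. Every member of $V_\kappa$ is coded by such a set. Therefore
$$V_\kappa\subseteq\mathrm{HOD}^W\subseteq\mathrm{HOD}^{V^*}\cap W\subseteq V\cap W=V_\kappa.$$
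This proves clause 3. ∎

## 7. Proofs of Theorem B and Corollary C

Let $\mathcal U=\{Z\subseteq\kappa:\kappa\in j(Z)\}$, a normal measure on $\kappa$. Since $j$ is the identity on $V_\kappa$, we have $V_\kappa\prec V_\lambda$. Applying $j$ gives $V_\lambda\prec V^M_{j(\lambda)}$.

*Proof of Theorem B.* For $\kappa<\eta<\lambda$, the embedding $j\restriction V_\eta$ belongs to $V^M_{j(\lambda)}$. It witnesses there that $V_\eta$ embeds elementarily into a rank initial segment, with critical point $\kappa$ sent above $\eta$. The same statement then holds in $V_\lambda$. So $\kappa$ is extendible in $V_\lambda$, and
$$Y_0=\{\alpha<\kappa:V_\alpha\prec V_\kappa\text{ and }V_\kappa\models\text{“}\alpha\text{ is extendible”}\}\in\mathcal U.$$

For each formula $\varphi(v_1,\dots,v_n,w)$ and each $a\in V_\kappa$, Rowbottom's theorem gives $Y_{\varphi,a}\in\mathcal U$ such that the truth value of $V_\kappa\models\varphi(\vec\alpha,a)$ is constant on increasing tuples $\vec\alpha$ from $Y_{\varphi,a}$. By normality,
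$$Y=\{\alpha\in Y_0:\alpha\in Y_{\varphi,a}\text{ for all }\varphi\text{ and all }a\in V_\alpha\}\in\mathcal U.$$

Apply Theorem A to $Y$. Clauses 1 and 3 follow from $X\subseteq Y$ and $\mathrm{HOD}^W=V_\kappa$. Clause 2 follows because $\{\alpha<\kappa:V_\alpha\prec V_\kappa\}$ is closed in $\kappa$ and contains $X$.

For clause 4, an ordinal definable closed unbounded class of $W$ is a club in $\kappa$ that belongs to $\mathrm{HOD}^{V^*}\subseteq V$. Since $Y$ is stationary in $V$, this club contains a member of $Y$ that is a limit point of $X$. That cardinal is singular in $W$ and extendible in $\mathrm{HOD}^W$. ∎

*Proof of Corollary C.* In a model of the second theory, HOD satisfies the first.

Conversely, let $j$ witness that $\kappa$ is $(n+1)$-huge, and put $\kappa_i=j^i(\kappa)$. The ultrafilter on $P(\kappa_n)$ derived from $j$ witnesses in $V_{\kappa_{n+1}}$ that $\kappa$ is $n$-huge [15, §24].

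Applying $j$ repeatedly to $V_{\kappa_0}\prec V_{\kappa_1}$, and using $V_{\kappa_{n+1}}\subseteq M$, gives $V_{\kappa_1}\prec V_{\kappa_{n+1}}$. So $\kappa$ is $n$-huge in $V_{j(\kappa)}$.

Theorem A therefore applies to $Y=\{\alpha<\kappa:V_\kappa\models\text{“}\alpha\text{ is }n\text{-huge”}\}$. It yields a model in which every uncountable regular cardinal is $n$-huge in HOD. The corollary follows by compactness. ∎
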